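\documentclass[11pt,oneside,reqno]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[breaklinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\eps{\varepsilon}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{\bf\large\MakeUppercase{The Critical Number of Relators of a Random Group}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random group in Gromov's model has $m$ generators and $N$ random reduced
relators of length $\ell$. It passes from infinite hyperbolic to trivial when
$N$ is roughly $(2m-1)^{\ell/2}$. Duchin, Jankiewicz, Kilmer, Leli\`evre,
Mackay and S\'anchez asked for the subexponential factor $g(\ell)$ such that the
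transition occurs at $N=(2m-1)^{\ell/2}/g(\ell)$, and conjectured that
hyperbolicity and triviality have the same threshold. Their bounds place $g$
between about $\ell^{1/4}$ and $\exp(\ell^{2/3+o(1)})$. We show that both
thresholds are at $g(\ell)=\ell^{4+o(1)}$. The proof treats relators as the
pieces of a random jigsaw puzzle.
\end{abstract}

\section{Introduction}

Gromov \cite{Gro93} proposed the following experiment. Fix a set of generators
and impose many long relators chosen at random. With few relators the group is
infinite and hyperbolic, and with many it collapses.
{\em How many relators does it take to make the group collapse?}

We use the model of \cite{Oll05,DJKLMS}. Fix $m\ge2$ and put $q=2m-1$. All
logarithms are to base $q$. Let $R_1,\dots,R_N$ be independent and uniform among
the $2mq^{\ell-1}$ reduced words of length $\ell$ in
$a_1^{\pm1},\dots,a_m^{\pm1}$, and let
\[
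G=\langle a_1,\dots,a_m\mid R_1,\dots,R_N\rangle .
\]
An event holds {\em with high probability} if its probability tends to $1$ as
$\ell\to\infty$. The basic theorem of the subject, due to Gromov \cite{Gro93}
and Ollivier \cite{Oll04}, concerns $N=q^{d\ell}$. With high probability $G$ is
infinite and hyperbolic if the density $d$ is less than $1/2$, and has order at
most two if $d>1/2$.

What happens at density $1/2$ is one of the open problems in the survey
\cite{Oll05}. Write $N=q^{\ell/2}/g(\ell)$. Building on an argument of Kozma,
Duchin, Jankiewicz, Kilmer, Leli\`evre, Mackay and S\'anchez \cite{DJKLMS} proved
that $G$ collapses if $g\le\ell^{1/4}/\log\ell$. They also proved that $G$ is
infinite and hyperbolic if $\log g\ge10^5\ell^{2/3}\log^{1/3}\ell$. We know of no
better published bounds. They posed the problem of finding the critical
function $g$, and conjectured that the thresholds for hyperbolicity and for
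triviality agree. We prove the following.

\begin{theorem}\label{thm:main}
Fix $m\ge2$ and $\eps>0$.
\begin{enumerate}[(i)]
\item If $N\le q^{\ell/2}\ell^{-4-\eps}$, then with high probability $G$ is
infinite, torsion-free and hyperbolic.
\item If $N\ge q^{\ell/2}\ell^{-4}\log^3\ell$, then with high probability $G$
has order at most two.
\end{enumerate}
\end{theorem}

Thus both thresholds are at $g=\ell^{4+o(1)}$, that is, at density
$\frac12-(4+o(1))\frac{\log\ell}{\ell}$. The theorem does not determine $g$ up
to a constant factor, which is the finest form of the question in \cite{DJKLMS}.

Throughout we write $\tau=\log\ell$ and assume that $\ell$ is large. The letter
$C$ denotes a constant depending only on $m$, whose value may change. The
notation $O(\cdot)$, $o(\cdot)$ may also depend on $\eps$.

The proof of (i) follows the principle that Bordenave, Feige and Mossel
\cite{BFM} used for random jigsaw puzzles. To rule out a false assembly, they
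look at a window of it. A constraint graph gives the probability that the
window fits together. The number of windows is bounded by grouping the pieces
into rigid tiles, and an isoperimetric argument finds a part of the window in
which the constraints outweigh the choices. For us the pieces are the relators,
the jigs are their letters, and an assembly is a van Kampen diagram.

The exponent $4$ is easy to guess. A generic diagram with $F$ faces has about
$3F$ boundaries between faces. Each boundary has a length and each face has a
starting point, which gives $\ell^{4F}$ choices. The difficulty is that a
relator, unlike a jigsaw piece, can be used many times. Ollivier
\cite{Oll04,Oll05} deals with this by keeping only the most frequently used
relators. What is kept is no longer planar, and we need windows with about
$\ell^2$ faces, so naming one neighbour of a piece already costs a factor
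$\ell^2$. We show that almost all copies of a relator are glued in the same way
along almost all of its length. This groups the relators into tiles.
Neighbours inside a tile are cheap to name, and Euler's formula pays, with
nothing to spare, for the neighbours in other tiles.

Section \ref{sec:loc} states our result on windows and deduces (i) from it.
Section \ref{sec:constraint} introduces the constraint graph and the union
bound. Section \ref{sec:tiles} constructs the tiles, and Section \ref{sec:iso}
contains the isoperimetric analysis. Part (ii) is proved in Section
\ref{sec:collapse}. Section \ref{sec:fin} discusses variants.

\section{Local Assembly}\label{sec:loc}

Until Section \ref{sec:collapse} we assume that
$N\le q^{\ell/2}\ell^{-4-\eps}$.

Write $R_i=u_ir_iu_i^{-1}$ without cancellation, with $r_i$ cyclically reduced.
We call $r_i$ a {\em core}, and use the cores as the relators of $G$. Counting
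the choices of $u_i$ shows that for every cyclically reduced word $w$ of length
$1\le j\le\ell$ with $j\equiv\ell\pmod 2$,
\begin{equation}\label{eq:core}
\tfrac12q^{-(\ell+j)/2}\le P[r_i=w]\le q^{-(\ell+j)/2}.
\end{equation}
We say that the cores are {\em generic} if each has length at least $3$, none
is a proper power, and none is a cyclic shift of another or of the inverse of
another. There are at most $Cq^{j/2}$ proper powers of length $j$. So by
\eqref{eq:core} the cores fail to be generic with probability at most
$C\ell Nq^{-\ell/2}+C\ell^2N^2q^{-\ell}=o(1)$.

We draw diagrams in their dual form; see \cite{BP}. A {\em picture} consists of
disjoint discs and disjoint arcs inside a large circle. Each disc has marked
{\em points} which, read clockwise, spell a core or its inverse. Every point is
thus an occurrence of a {\em position} in a core. Every point is the end of
exactly one arc, and an arc between two points joins mutually inverse letters.
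Arcs may also end on the large circle, where they spell the boundary word, or
be closed curves. A word is trivial in $G$ if and only if it is the boundary
word of a picture. A picture with empty boundary word is {\em spherical}.

Suppose that an arc joins the points $u$ and $u'$. Let $v$ be the next point
clockwise from $u$, and $v'$ the next point counterclockwise from $u'$. If $v$
and $v'$ are joined, we call the two arcs {\em parallel}. If they are not
joined but carry inverse letters, we may cut their arcs, join $v$ to $v'$
alongside $uu'$, and join the two remaining ends to each other. We call this
bridge move a {\em zip}. A {\em dipole} is an arc joining two occurrences of the
same position. Its two discs can be cancelled without changing the boundary
word. A picture is {\em irreducible} if no sequence of zips, including the empty
sequence, produces a dipole.

A {\em window} is a nonempty set $W$ of discs of a picture. Its boundary
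$\partial W$ is the set of points on $W$ that are not joined to points on $W$.
Put $K=\ell^2\tau^3$. Our main result on windows is the following.

\begin{theorem}\label{thm:window}
With high probability, every window $W$ with $|W|\le K$ in every irreducible
picture satisfies $|\partial W|>|W|/\tau$.
\end{theorem}

In place of the local-to-global principle used in \cite{Oll05,DJKLMS}, we use
planar separators.

\begin{lemma}[Lipton and Tarjan \cite{LT}]\label{lem:sep}
For every $Q\ge1$, from a planar graph with $n$ vertices one can delete at most
$Cn/\sqrt Q$ vertices so that each remaining component has at most $Q$ vertices.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Take an irreducible picture with $F$ discs and a boundary word of length $b$.
Apply Lemma \ref{lem:sep} with $Q=K$ to the adjacency graph of the discs. The
remaining components and the single deleted discs partition the picture into
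windows. Every arc between two windows meets a deleted disc. Summing Theorem
\ref{thm:window} over the windows gives $F/\tau\le b+2\ell\cdot CF/\sqrt K$, and
so
\[
F\le2\tau b .
\]
A picture with the fewest discs for its boundary word is irreducible. Hence $G$
has a linear isoperimetric inequality and is hyperbolic.

Taking $b=0$, we see that all discs of a spherical picture can be removed by
zips and cancellations of dipoles. Every element of $\pi_2$ of the presentation
complex is represented by a spherical picture, and these moves do not change
the element \cite{BP}. So the complex is aspherical and $G$ is torsion-free. If
$G$ were trivial, the complex would be contractible, and its Euler
characteristic $1-m+N$ would be $1$. So $G$ is infinite for the largest
permitted $N$. For smaller $N$ the group maps onto this one.
\end{proof}

\section{The Constraint Graph}\label{sec:constraint}

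Theorem \ref{thm:window} is proved by a union bound over small systems of
equations between the letters of the cores.

\begin{definition}
A {\em pattern} consists of lengths $j_1,\dots,j_f$, where $f\ge1$, and a set of
equations $x=y^{\pm1}$ between positions in $f$ words of these lengths. Its
{\em constraint graph} has the positions as vertices and the equations as edges.
As in \cite{BFM}, let $\gamma$ be the number of vertices minus the number of
components. The {\em excess} of the pattern is
\[
\ex=\tfrac12(j_1+\dots+j_f)-\gamma .
\]
A {\em realization} is a tuple of distinct indices $(i_1,\dots,i_f)$ whose cores
have the given lengths and satisfy the equations.
\end{definition}

\begin{lemma}\label{lem:constraint}
A given tuple of distinct indices is a realization with probability at most
$(2q^{-\ell/2})^fq^{\ex}$.
\end{lemma}

\begin{proof}
Choose the letters of $f$ reduced words one at a time. Only the first position
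in each component of the constraint graph is free. It has at most $q$ values, or
$2m\le2q$ if it begins a word. So there are at most $2^fq^{\sum j_i-\gamma}$
solutions. Now apply \eqref{eq:core}.
\end{proof}

We count patterns by writing them down. A {\em code} is a prefix-free set of
strings over an alphabet of $q$ symbols, fixed before the relators are sampled.
Its strings are called {\em descriptions}. Each description specifies a pattern
and some disjoint sets $I_1,I_2,\ldots\subset\{1,\dots,f\}$. It is
{\em realized} if the pattern has a realization for which $h\mapsto i_h$ is
increasing on each $I_c$. Its {\em cost} is its length minus
$\sum_c\log|I_c|!$. It is {\em cheap} if
\[
\mathrm{cost}+\ex<(4+\eps/2)\tau f .
\]
We will use that an integer in a known range of size $n$ can be written with
$\log n+1$ symbols, and an arbitrary integer $n\ge0$ with $C\log(2+n)$ symbols.

\begin{lemma}\label{lem:union}
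For any code, with high probability no cheap description is realized.
\end{lemma}

\begin{proof}
At most $N^f/\prod_c|I_c|!$ tuples are increasing on each $I_c$. By Lemma
\ref{lem:constraint}, a cheap description of length $\lambda$ is realized with
probability at most $q^{-\lambda}(2\ell^{-\eps/2})^f$. The sum of $q^{-\lambda}$
over a prefix-free set is at most $1$.
\end{proof}

\begin{lemma}\label{lem:main}
There is a code with the following property. Suppose that the cores are generic
and that some irreducible picture has a window $W$ with $|W|\le K$ and
$|\partial W|\le|W|/\tau$. Then a cheap description is realized.
\end{lemma}

Theorem \ref{thm:window} follows at once from Lemmas \ref{lem:union} and
\ref{lem:main}. The next two sections prove Lemma \ref{lem:main}. The code will
have two parts, told apart by the first symbol. They are given in the proof of
Lemma \ref{lem:dev} and at the end of Section \ref{sec:iso}.

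\section{Seams and Tiles}\label{sec:tiles}

Fix a window $W$ as in Lemma \ref{lem:main}, and put $F=|W|$. Suppose, for a
contradiction, that no cheap description is realized. From now on we only
consider the cores that appear in $W$, and the arcs with both ends on $W$. Let
$\kappa>0$ be a small constant, to be chosen in terms of $m$ and $\eps$. The
constants $C$ do not depend on $\kappa$.

A {\em band} is a maximal family of consecutive parallel arcs. No band goes all
the way around a disc, because the cores are generic and there is no dipole.

\begin{lemma}\label{lem:bands}
There are at most $4F$ bands.
\end{lemma}

\begin{proof}
Keep one arc of each band. By Euler's formula, a component of the resulting
plane graph with $n$ vertices and at least one edge has $3n-6+\sum_w(3-k(w))$
edges, where $w$ runs over its boundary walks and $k(w)$ is the length of $w$.
A walk with $k(w)\le2$ passes a point of $\partial W$. Otherwise two adjacent
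letters of a core would cancel, or a band could be extended. So there are at
most $3F+2|\partial W|$ bands.
\end{proof}

The {\em multiplicity} $\mu(r)$ of a core $r$ is the number of discs of $W$ that
carry $r^{\pm1}$. Any position or interval of $r$ is given the same
multiplicity. {\em Level} $t$ is the set of cores with $\mu(r)\ge t$, and sums
over $t$ run over the nonempty levels. The use of levels is due to Ollivier
\cite{Oll04}; see also \cite{BHK}.

Let $n(x,y)$ be the number of arcs joining occurrences of the positions $x$ and
$y$. Note that $n(x,x)=0$. Define the {\em deviations}
\[
\delta(x,y)=1-\frac{n(x,y)}{\max(\mu(x),\mu(y))},\qquad
\delta(x)=\min_y\delta(x,y).
\]
The next lemma says that most positions are nearly always glued to the same
partner.

\begin{lemma}\label{lem:dev}
We have $\sum_x\mu(x)\delta(x)\le C\tau^2F$.
\end{lemma}

\begin{proof}
For each core of level $t$, choose two of its discs independently and uniformly.
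Form the pattern on the cores of level $t$ whose equations come from those bands
at the chosen discs that end on cores of level $t$. The first part of our code
lists the lengths of the cores and the ends of the bands. So a pattern with
$f\le K$ cores and $b$ bands has a description of cost at most $C\tau(f+b)$. Our
pattern is realized, so its excess is at least $-C\tau(f+b)$. By Lemma
\ref{lem:bands}, the expectations of $f+b$ sum over the levels to at most $CF$.
Hence the expected excesses $e_t$ satisfy
\begin{equation}\label{eq:crude}
\sum_tw_te_t\ge-C\tau F\qquad\text{for all weights }w_t\in[0,1].
\end{equation}

We bound $e_t$ from above in two ways. Order the positions by decreasing
multiplicity, and write $y\prec x$ if $y$ comes first. Let $b(x)$ be the number
of occurrences of $x$ in $\partial W$, so that $\mu(x)=b(x)+\sum_yn(x,y)$.

First, $\gamma$ is at least the number of positions that are joined, in the
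first chosen disc, to an earlier position. Take
$w_t=t^{1-1/\tau}-(t-1)^{1-1/\tau}$ and put $\omega(x)=\mu(x)^{-1/\tau}$. Then
\begin{align*}
\sum_tw_te_t
&\le\sum_x\omega(x)\Big(\frac{\mu(x)}2-\sum_{y\prec x}n(x,y)\Big)\\
&\le\frac{|\partial W|}2-\frac12\sum_{y\prec x}n(x,y)\big(\omega(x)-\omega(y)\big).
\end{align*}
We have $\omega(x)\ge K^{-1/\tau}\ge q^{-3}$, and $1-z^{1/\tau}\ge(1-z)/\tau$
for $0<z\le1$. So \eqref{eq:crude} gives
\begin{equation}\label{eq:Delta}
\Delta:=\sum_{y\prec x}n(x,y)\Big(1-\frac{\mu(x)}{\mu(y)}\Big)\le C\tau^2F .
\end{equation}

Second, the excess is the sum over positions of $1/c-1/2$, where $c$ is the size
of the component of the position. Let $Y_1,Y_2$ be the positions joined to $x$
in the two chosen discs, with a dummy value for a point of $\partial W$. Let
$B_{x,t}$ be the event that $Y_1$ or $Y_2$ is not a position of level $t$.
Outside $B_{x,t}$ we have $c\ge2$, and $c\ge3$ if $Y_1\ne Y_2$. So $x$
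contributes at most
$\frac23\mathbf 1\{B_{x,t}\}-\frac16\mathbf 1\{Y_1\ne Y_2\}$. Moreover,
\[
\sum_x\sum_{t\le\mu(x)}P[B_{x,t}]\le2(|\partial W|+\Delta),\qquad
P[Y_1=Y_2]\le\frac{b(x)+\max_yn(x,y)}{\mu(x)} .
\]
Now \eqref{eq:crude} with $w_t=1$ gives
$\sum_x(\mu(x)-\max_yn(x,y))\le C\tau^2F$. Finally, if $y$ is the most frequent
partner of $x$, then
\[
\mu(x)\delta(x)\le\mu(x)-n(x,y)+n(x,y)\Big(1-\frac{\mu(x)}{\mu(y)}\Big)_+ .
\]
The last terms sum over $x$ to at most $\Delta$.
\end{proof}

Define the deviation of a band to be the least $\delta(x,y)$ over its arcs. By
Lemma \ref{lem:bands} there is $j\le\lceil1/\kappa\rceil$ such that, with
\[
\eta=\tau^{-5j},\qquad\eta'=\tau^{-5(j+1)},
\]
at most $4\kappa F$ bands have deviation in $(\eta',\eta]$. Put
$\Lambda=\tau^3/\eta$. Note that $\log\Lambda=O(\log\tau)$ and
$\eta'\Lambda=o(1)$.

Call a pair $\{x,x'\}$, and its two positions, {\em faithful} if
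$\delta(x,x')\le\eta$. A position lies in at most one faithful pair. The letters
at $x$ and $x'$ are equal or inverse. So a direction along the cyclic core of
$x$ determines a direction along that of $x'$ in which the same letter is read.
Let $y$ and $y'$ be the next faithful positions in these directions. We link
$\{x,x'\}$ to $\{y,y'\}$ if the latter is a faithful pair and the words read from
$x$ to $y$ and from $x'$ to $y'$ are equal. A chain of links cannot return to a
pair, because the cores are generic and no nonempty reduced word is its own
inverse.

A {\em seam} $s$ is a maximal chain. It spans two intervals of the cores, its
{\em sides}, which spell the same word. The seam {\em matches} corresponding
positions in its sides, faithful or not. All sides of all seams are disjoint.
Let $\mu(s)$ be the larger multiplicity of the two sides, and $\delta(s)\le\eta$
the least deviation of a pair in $s$. Call $s$ {\em tight} if
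$\delta(s)\le\eta'$. The possibly empty interval between two consecutive sides
on a core is a {\em gap}. A core without sides is {\em bare}, and counts as a
single gap.

\begin{lemma}\label{lem:seams}
The sum of $\mu(s)$ is at most $12F$ over all seams, and at most $12\kappa F$
over the seams that are not tight.
\end{lemma}

\begin{proof}
At least $(1-\eta)\mu(s)$ arcs join the pair of least deviation in $s$, and a
band contains at most two of them. Suppose that such a band runs past an end of
$s$ and reaches a faithful position, and let $z$ be the first one reached. The
arc at $z$ does not lead to the faithful partner of $z$, since otherwise $s$
could be extended. There are four candidates for $z$, and each has at most
$\eta\mu(s)$ such arcs. So at least $\mu(s)/3$ of these bands meet no faithful
position beyond the ends of $s$. Such a band determines $s$ and has deviation
$\delta(s)$. Now use Lemma \ref{lem:bands} and the choice of $\eta$.
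\end{proof}

Next we tidy the picture. Whenever an arc joins two positions matched by a seam,
we zip along the whole seam. The two occurrences of its sides are then
{\em sewn} to each other, and later zips do not touch them. So the process ends.
An occurrence of a side that is not sewn is {\em loose}. No arc at a loose side
joins two matched positions.

Each of these zips creates an arc between matched positions $x,x'$ and destroys
the arcs at the two points involved. If both destroyed arcs joined $x$ to $x'$,
then so does the second new arc. No arc between another matched pair is
destroyed. So $n(x,x')$ never decreases for a matched pair. Let $n(s)$ be the
final number of sewn pairs of sides of $s$, and $u(s)$ the number of its loose
sides. Then
\begin{equation}\label{eq:sewn}
n(s)\ge(1-\delta(s))\mu(s),\qquad u(s)\le2\delta(s)\mu(s),\qquad
\sum_su(s)=o(F).
\end{equation}
The deviations here and below refer to the original picture. The new picture is
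irreducible and $|\partial W|$ has not grown, so Lemma \ref{lem:bands} still
holds. Every position $x$ in a side of $s$ has $\delta(x)\ge\delta(s)$, and
every position in a gap has $\delta(x)>\eta$. So Lemma \ref{lem:dev} and
\eqref{eq:sewn} show that
\begin{equation}\label{eq:free}
\text{at most $\Lambda F$ points of $W$ lie in gaps or in loose sides.}
\end{equation}
Let $E=\sum_sn(s)$, and let $F_0$ be the number of discs with a bare core.

Let $\Phi$ be the plane graph whose vertices are the discs of $W$ and whose $E$
edges are the sewn pairs. Its components are the {\em tiles}. A tile may be
large and may use a core many times, so we cut the tiles into small parts.

Let $H$ be the graph whose vertices are the sides and whose edges are the seams
and the gaps between sides. Let $\tilde H$ be the graph whose vertices are the
occurrences of sides in $W$ and whose edges are the sewn pairs and the
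occurrences of these gaps. Then $\tilde H$ is planar, has degrees at most $3$ and
at most $24F$ vertices, and maps to $H$. Put $Q=\lceil\kappa^{-2}\rceil$.

\begin{lemma}\label{lem:atoms}
One can delete edges of $H$ of total multiplicity at most $C\kappa F$, including
all seams that are not tight, so that every component has at most $Q$ vertices.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sep}, the vertices of $\tilde H$ can be split into sets $B$ of
size at most $Q$ by cutting $C\kappa F$ edges. For $i\ge1$, let $B_i$ be the set
of sides with at least $i$ occurrences in $B$. A side $v$ lies in exactly
$\mu(v)$ members of the family $(B_i)_{B,i}$. Let $e=vv'$ be an edge of $H$. The
number of members containing exactly one of $v,v'$ is at most the number $z(e)$
of occurrences of $v$ or $v'$ at which the edge over $e$ is missing or cut. By
\eqref{eq:sewn}, $\sum_ez(e)\le C\kappa F$.

As in the rounding scheme of \cite{KT}, order the family at random and assign
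each side to the first member containing it. The ends of $e$ are separated with
probability at most $z(e)/\mu(e)$. So for some order the separated edges have
total multiplicity at most $C\kappa F$. Delete them and the seams that are not
tight, and use Lemma \ref{lem:seams}.
\end{proof}

The components left by Lemma \ref{lem:atoms}, and the bare cores, are the
{\em atoms}. An atom is {\em closed} if it meets no deleted edge. Assign each gap
to the side before it, so that every gap belongs to one atom. In each atom fix
a spanning tree with as many gap edges as possible. A {\em copy} of the atom is a
lift of this tree to $\tilde H$, together with the gaps assigned to it. A copy
of a bare core is one of its discs. Different copies are disjoint, and a copy
of a closed atom consists of whole discs.

Let $\mu^*$ be the largest multiplicity of a side in an atom. Lift the tree one
edge at a time, starting from that side. By \eqref{eq:sewn}, each edge stops at
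most $\eta'\mu^*$ of the lifts, so there are at least $(1-Q\eta')\mu^*$ copies.
Call a side or a gap point of $W$ {\em stray} if it lies in no copy of an atom.
By \eqref{eq:free} and $\eta'\Lambda=o(1)$,
\begin{equation}\label{eq:stray}
\text{there are $o(F)$ stray sides and stray points.}
\end{equation}

Finally, we group the letters whose gluing remains to be described. A
{\em variable} is a position in a gap, or a pair of positions matched by a seam.
Put $L=\lceil Q\Lambda/\kappa\rceil$. We form {\em units} of at most $L$
variables as follows.
\begin{itemize}
\item If an atom has at most $L$ gap positions, they form one unit, possibly
empty. Its copies are the copies of the atom.
\item If an atom has more than $L$ gap positions, cut each of its gaps into as
few intervals of length at most $L$ as possible. Each interval is a unit, with
one copy in each copy of the atom.
\item Cut each seam $s$ with $u(s)>0$ in the same way. Each interval is a unit,
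with one copy in each of the $u(s)$ loose sides.
\end{itemize}
A unit of the first kind whose atom is closed is {\em plain}. All other units
are {\em special}. An atom that is not closed has at most $\mu(e)$ copies, where
$e$ is a deleted edge meeting it. Units of the second kind have at most
$(Q+1)\Lambda F/L$ copies in all, and those of the third kind at most
$\sum_su(s)+\Lambda F/L$. Therefore
\begin{equation}\label{eq:special}
\text{the special units have at most $C\kappa F$ copies in all.}
\end{equation}
The plain units have at most $F$ copies in all. The multiplicity of a unit is
its number of copies. It is at most the multiplicity of every core on which
its variables lie.

\section{Isoperimetric Analysis}\label{sec:iso}

The following inequality pays for naming the neighbours of the units. It is
essentially tight when all cores are bare and the discs form a triangulation.

\begin{lemma}\label{lem:euler}
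Let $\cT$ be the set of all copies of some collection of units. Let $P$ be the
number of unordered pairs of copies in $\cT$ that belong to different units and
are joined by an arc. Then
\[
2(P-|\cT|)\le3F-E+F_0+C\kappa F .
\]
\end{lemma}

\begin{proof}
Regard $\Phi$ as drawn on the sphere, and call the components of its complement
{\em regions}. A tile has one boundary walk in each adjacent region. The tiles
and the regions are the vertices of a tree whose edges are the walks. Let $k(w)$
be the length of the walk $w$, with $k(w)=1$ if its tile has no edges. For a
tile $\theta$ with $F_\theta$ discs and $E_\theta$ edges, Euler's formula gives
\begin{equation}\label{eq:tile}
S(\theta):=3F_\theta-E_\theta+\mathbf 1\{E_\theta=0\}
=6+\sum_{w\in\theta}(k(w)-3).
\end{equation}
For a region $\rho$, put $\sigma(\rho)=\sum_{w\in\rho}(k(w)+3)-6$. Since the
walks form a tree,
\begin{equation}\label{eq:sigma}
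\sum_\rho\sigma(\rho)=\sum_\theta S(\theta)-6\le3F-E+F_0+o(F).
\end{equation}
The error term counts the discs that have sides, all of them loose.

We claim that
\begin{equation}\label{eq:spare}
\sigma(\rho)\ge|\{w\in\rho:k(w)\ne3\}|,
\end{equation}
except for $o(F)$ regions, where it fails by at most $3$. If $\rho$ has $h\ge2$
walks, then $\sigma(\rho)\ge4h-6\ge h$. So a failure needs a single walk with
$k(w)\le2$. Only $o(F)$ walks pass a loose side or a point of $\partial W$.
Along any other such walk, the gaps are joined to themselves by disjoint arcs
in a disc, so they spell a freely trivial word. If $k(w)=1$, this contradicts
the fact that the cores are cyclically reduced. If $k(w)=2$, the two gaps
spell the same word, and a seam could be extended across them. This proves the
claim.

The copies of units can be drawn as disjoint connected subsets of the thickened
tiles. Go around a walk $w$ and list the copies in $\cT$ whose gaps or intervals
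it passes, empty gaps included. Merge cyclically consecutive equal entries, and
call the resulting entries {\em runs}. Their number $\nu(w)$ satisfies
\begin{equation}\label{eq:runs}
\nu(w)\le k(w)+2i(w),
\end{equation}
where $i(w)$ is the number of copies on $w$ of units of the second or third kind.

Let $P_\rho$ be the number of pairs of runs in $\rho$ that are joined by an arc
and are not consecutive on one walk. Then
\begin{equation}\label{eq:P}
P\le\sum_\rho P_\rho+C\kappa F .
\end{equation}
Indeed, a pair counted by $P$ but by no $P_\rho$ has consecutive runs, and so
lies in one tile. It may consist of two special copies, and by planarity and
\eqref{eq:special} there are at most $C\kappa F$ such pairs. Otherwise it
consists of a plain copy and an interval of a loose side. That interval has only
one run, so it is in at most two such pairs.

Call $\rho$ {\em active} if $P_\rho>0$. Call a walk active if it has a run and
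lies in an active region. Let $o_\theta$ be the number of active walks of
$\theta$, and $d_\theta$ the number of copies from $\cT$ in $\theta$. A
{\em leaf} is a tile with exactly one active walk, which has exactly one run.
Put $\nu'(w)=0$ on the active walk of a leaf, and $\nu'(w)=\nu(w)$ otherwise.

Consider the simple planar graph on the runs of an active region $\rho$ whose
edges are the $P_\rho$ pairs. For each walk with two runs, add an edge between
them. For each walk with at least three runs, add a cycle through them and a
new vertex, on the side of the tile, joined to all of them. A simple planar
graph on $n\ge3$ vertices has at most $3n-6$ edges. So each active walk
contributes $\nu(w)+3$ to the resulting bound on $P_\rho+6$, or only $3$ if
$\nu(w)=1$. In particular,
\[
P_\rho\le\sum_{w\in\rho\text{ active}}(\nu'(w)+3)-6 .
\]
If $\rho$ has only two runs, then $P_\rho=1$, and this still holds unless both
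runs are on leaves. In that case $2P_\rho\le\sigma(\rho)$, and we set $\rho$ and
the two leaves aside. Every other active region satisfies
\[
2P_\rho-\sigma(\rho)\le\sum_{w\in\rho\text{ active}}(2\nu'(w)-k(w)+3)-6 .
\]
The active walks form a forest, so the number of these regions is at least
$\sum(o_\theta-1)$, summed over the remaining tiles with $o_\theta\ge1$. Summing
over the same tiles, we obtain
\begin{equation}\label{eq:B}
\begin{gathered}
\sum_{\rho\text{ active}}(2P_\rho-\sigma(\rho))\le\sum_\theta A(\theta),\\
A(\theta)=\sum_{w\in\theta\text{ active}}(2\nu'(w)-k(w)+3)-6(o_\theta-1).
\end{gathered}
\end{equation}

For a leaf, $A(\theta)\le2\le2d_\theta$. For any other of these tiles, draw the
bipartite plane multigraph between its active walks and the copies on them, with
one edge for each run. It has at least three vertices. It has no face bounded by
two parallel edges, since consecutive runs belong to different copies. So it has
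at most $2d_\theta+2o_\theta-4$ edges, and \eqref{eq:runs} gives
\[
A(\theta)\le2d_\theta+2-o_\theta+2\sum_{w\in\theta}i(w).
\]
The terms $i(w)$ sum to at most $C\kappa F$. Also, at most $C\kappa F$ tiles
contain a special copy or a stray side.

It remains to consider a tile $\theta$ that contains neither and has
$A(\theta)=2d_\theta+1$. Then $o_\theta=1$, $d_\theta\ge2$, and the active walk
has $k(w)=\nu(w)=2d_\theta-2$. The tile consists of $d_\theta$ copies of one
closed atom, with all sides sewn, so $d_\theta$ divides $S(\theta)$. It does not
divide $6+(k(w)-3)=2d_\theta+1$. By \eqref{eq:tile}, $\theta$ has another walk
$w'$ with $k(w')\ne3$. This walk has a run and is not active, so its region is
not active. By \eqref{eq:spare}, the number of such tiles is at most
$\sum_{\rho\text{ not active}}\sigma(\rho)+o(F)$.

Together with \eqref{eq:B}, these bounds give
\[
2\sum_\rho P_\rho\le\sum_\rho\sigma(\rho)+2|\cT|+C\kappa F .
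\]
The lemma follows from \eqref{eq:sigma} and \eqref{eq:P}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}]
List the units as $U_1,U_2,\dots$ in order of decreasing multiplicity, and order
their variables accordingly. There are at most $2K$ units. For each level $t$ we
build a random pattern on its $f_t$ cores. Impose the equations of every seam
whose two cores are in level $t$. For each unit of multiplicity at least $t$,
choose a uniformly random copy. Impose the equations of all arcs from this copy
to copies of the same or earlier units. These units also have multiplicity at
least $t$, so all the positions involved are in level $t$. The pattern is
realized, and $\sum_tf_t=F$.

\medskip
{\em The excess.}
An arc between two copies of units joins two different variables, since it is
not a dipole and does not join matched positions. The equations of the seams,
together with the equations from each variable to an earlier one, form a forest
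in the constraint graph. Sum the expected number of edges of this forest over
$t$. A seam $s$ is present in at least $n(s)$ levels, so the seams account for
all sewn arcs. A unit is present in as many levels as it has copies, so each arc
between copies of units is counted once. Only the arcs at stray points are
missed. The cores of all levels have total length equal to the number of points
on $W$, which is $|\partial W|$ plus twice the number of arcs. So by
\eqref{eq:stray} the expected excesses sum to $o(F)$.

\medskip
{\em The cost.}
The second part of our code describes such a pattern in three steps. We bound
the expected cost of each step, summed over all levels.

(a) {\em Cores and seams.} Take the part of $H$ on the cores of level $t$.
Without the deleted edges its components have at most $Q$ vertices, so they can
be listed with $O(1)$ symbols per vertex. We then give:
\begin{itemize}
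\item each deleted edge, and the length of each side whose seam is absent, with
$C\tau$ symbols each;
\item the length $j$ of each gap, bare cores included, with $C\log(2+j)$ symbols;
\item the length and relative direction of each seam, with $\tau+O(1)$ symbols;
\item for each core that is not bare, a marked side and the distance from it to
the start of the word, with $\tau+O(1)$ symbols and $O(1)$ more per side.
\end{itemize}
A seam $s$ is present in at most $n(s)+u(s)$ levels, and exactly one of its sides
is present in at most $u(s)$ levels. The gaps cost $O(F\log\tau)$ in all, by
\eqref{eq:free} and the concavity of the logarithm. With \eqref{eq:sewn} and
Lemma \ref{lem:atoms}, this step costs at most
\[
\tau(E+F-F_0)+C\kappa\tau F+O(F\log\tau).
\]

(b) {\em Units.} We flag the components from (a) that are plain units of
multiplicity at least $t$. We specify each special unit of multiplicity at least
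$t$ with $C\tau$ symbols. Give $U_i$ the {\em class} $\lfloor\log i\rfloor$, and
record the class of each unit with $O(\log\tau)$ symbols.

The order in which the plain units of one class are listed is at our disposal.
We choose it so that the indices of their first cores increase, and we let these
cores form a set $I_c$. Suppose that the level has $p$ units, of which $p_c$ are
in class $c$. There are at most $3\tau$ classes, so
$\prod_cp_c!\ge p!/(3\tau)^p$. Omitting a special unit from a class divides this
product by at most $2K$. So the sets $I_c$ lower the cost by at least
$\sum_{i\le p}\log i$, up to an error of $O(\log\tau)$ for each unit and $C\tau$
for each special unit. Write $i(X)$ for the index of the unit of a copy $X$. By
\eqref{eq:special}, this step costs at most
\[
-\sum_X\log i(X)+C\kappa\tau F+O(F\log\tau),
\]
where $X$ runs over all copies of all units.

(c) {\em Equations between units.} For each chosen copy, go through the copies
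of earlier units to which it is joined, and name their units. The unit $U_i$ is
named by its class and its place in the class, with $\log i+O(\log\tau)$
symbols. Then list the arcs, grouped into strands. A strand is what is left of a
band after cutting at the ends of all sides and all interval units. There are
$O(F)$ strands in $W$. A unit has at most $L$ variables and a copy has at most
$L$ neighbours, so a strand costs $O(\log L)=O(\log\tau)$. Summed over the
levels, each copy is chosen once in expectation. So this step costs at most
\[
\sum_{\{X,X'\}}\log\min(i(X),i(X'))+O(F\log\tau),
\]
where the sum is over pairs of copies of different units joined by an arc.

\medskip
For $x\ge0$ let $\cT_x$ be the set of copies with $\log i(X)>x$, and let $P_x$
count its pairs as in Lemma \ref{lem:euler}. The two sums in (b) and (c) add up
to
\[
\int_0^{\log(2K)}(P_x-|\cT_x|)\,dx .
\]
Since $\log(2K)=2\tau+O(\log\tau)$, Lemma \ref{lem:euler} bounds this by
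\[
\tau(3F-E+F_0)+C\kappa\tau F+O(F\log\tau).
\]
When we add (a), the terms $E$ and $F_0$ cancel. So the expectation of cost plus
excess, summed over the levels, is at most
\[
(4+C\kappa+o(1))\,\tau\sum_tf_t .
\]
Choose $\kappa$ so that $C\kappa<\eps/4$. Then for some level and some choice of
copies the description is cheap. This is the desired contradiction.
\end{proof}

\section{Collapse}\label{sec:collapse}

We now prove Theorem \ref{thm:main}(ii). Like Kozma's argument in \cite{DJKLMS},
the proof derives new relations from old ones. We glue on one fresh relator at
a time, using all four choices from the count in the introduction.

Adding relators passes to a quotient, so we may take
$N=\lceil q^{\ell/2}\ell^{-4}\tau^3\rceil$. Put $T=2\lceil5\tau\rceil$ and
$\lambda=\ell/(4T)$. Split off $T+2$ disjoint batches of
$N'=\lfloor N/(T+2)\rfloor$ relators. The {\em mass} of a set of words is
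\[
M(\cS)=\sum_{w\in\cS}q^{-|w|/2}.
\]

\begin{lemma}\label{lem:grow}
Fix a nonempty set $\cS$ of cyclically reduced words with lengths in
$[\ell/3,\ell]$, and sample a batch. With probability $1-o(1/T)$, uniformly in
$\cS$, there is a set $\cS'$ of cyclically reduced words with
$M(\cS')\ge qM(\cS)$, such that every $w\in\cS'$ satisfies the following.
\begin{enumerate}[(i)]
\item It is a consequence of one word $z\in\cS$ and one relator of the batch.
\item The difference $|w|-|z|$ lies in $[\lambda,2\lambda]$ and has the parity of
$\ell$.
\item As a cyclic word, it contains every reduced word of length $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
A {\em derivation} consists of the following data:
\begin{itemize}
\item a word $z=us\in\cS$ with $\ell/8\le|s|\le\ell/4$;
\item a word $v$ such that $uv$ and $s^{-1}v$ are cyclically reduced, and
$|v|-|s|$ lies in $[\lambda,2\lambda]$ and has the parity of $\ell$;
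\item a rotation of $uv$, giving a word $w$, and a rotation of $s^{-1}v$, giving a
word $c$.
\end{itemize}
If $z$ and $c$ are trivial in a group, then so is $w$. Call the derivation
{\em clean} if $v$ contains every reduced word of length $3$, and no subword of
$v$ of length $\lceil\lambda/2\rceil$ occurs at a second place in the cyclic word
$uv$.

Given $u$, $s$ and $|v|$, there are at least $q^{|v|}/C$ choices of $v$, since
only two values of its first letter and two of its last are forbidden. Almost
all of them are clean. Indeed, a repetition at two given places has a constraint
graph made of paths and cycles. It forces at least $\lambda/4$ letters of $v$,
and $\ell^2q^{-\lambda/4}=o(1)$.

A pair $(w,c)$ has at most one clean derivation. To see this, note that $v$ is a
maximal common stretch of the cyclic words $w$ and $c$, because $z$ is
cyclically reduced. It covers at least $(|c|+\lambda)/2$ letters of $c$. So the
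stretches of two derivations share an interval of $c$ of length at least
$\lambda/2$. By cleanness they align it with the same place in $w$, and by
maximality they coincide.

Let $\mathcal C(w)$ be the set of words $c$ such that $(w,c)$ has a clean
derivation. Let $\cS'$ be the set of words $w$ such that some core of the batch
lies in $\mathcal C(w)$. Then (i)--(iii) hold. Put
$p(w)=N'P[r_1\in\mathcal C(w)]$. Given $w$, there are at most $\ell^4$ choices of
the lengths and rotations, and at most $2q^{|s|}$ choices of $s$. So by
\eqref{eq:core},
\[
p(w)\le2\ell^4N'q^{-\ell/2}q^{-\lambda/2}=o(1),
\]
and hence $P[w\in\cS']\ge p(w)/2$.

By \eqref{eq:core} again, a clean derivation contributes at least
$\frac12N'q^{-\ell/2}q^{-|z|/2}q^{-|v|}$ to $\sum_wq^{-|w|/2}p(w)$. Sum over $z$,
$|s|$, $|v|$, $v$ and the two rotations. This gives
\[
\mathbb E M(\cS')\ge\frac12\sum_wq^{-|w|/2}p(w)
\ge\frac{\ell^3\lambda N'q^{-\ell/2}}{C}M(\cS)\ge\frac{\tau}{C}M(\cS).
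\]

Let $Y_i$ be the mass of the words $w$ for which the $i$th core of the batch lies
in $\mathcal C(w)$. Always $Y_i\le\ell^3q^{-\lambda/2}M(\cS)$, and
$\sum_i\mathbb EY_i\le2\mathbb EM(\cS')$. Removing the $i$th relator changes
$M(\cS')$ by at most $Y_i$. So the Efron--Stein inequality gives
\[
\operatorname{Var}M(\cS')\le\sum_i\mathbb EY_i^2
\le2\ell^3q^{-\lambda/2}M(\cS)\,\mathbb EM(\cS').
\]
The lemma follows from Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Choose $j\equiv\ell\pmod2$ with $\ell/2-2<j\le\ell/2$, and let $\cS_0$ be the set
of cores of length $j$ in the first batch. By \eqref{eq:core}, its expected size
is at least $q^{j/2}\ell^{-4}\tau^2/C$. The events that different words belong to
$\cS_0$ are negatively correlated. So with high probability
$M(\cS_0)\ge\ell^{-4}$.

Apply Lemma \ref{lem:grow} with each of the next $T$ batches. With high
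probability we obtain a set $\cS_T$ of words that are trivial in $G$, with
$M(\cS_T)\ge q^T\ell^{-4}\ge\ell^6$. Their lengths are at most
$j+2\lambda T\le\ell$, and have the parity of $\ell$ because $T$ is even.

Let $x\ne y$ be two of the $2m$ letters, and choose a letter
$t\notin\{x^{-1},y^{-1}\}$. In each word of $\cS_T$, replace one cyclic
occurrence of $tyt$ by $txt$. The new words are cyclically reduced, and each
arises at most $\ell$ times, so they have mass at least $\ell^5$. By
\eqref{eq:core}, the number of relators in the last batch whose core is one of
them is binomial with mean at least $\frac12N'q^{-\ell/2}\ell^5\ge\ell$. So with
high probability there is such a relator, and then $x=y$ in $G$. Thus all the
generators and their inverses are equal, and $|G|\le2$.
\end{proof}

\section{Variants}\label{sec:fin}

We end with two questions that are not settled here.

The density model is sometimes defined with cyclically reduced relators. The
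choice makes no difference at a fixed density, but it should matter at our
precision. In our model, \eqref{eq:core} shows that the cores of each admissible
length have the same expected mass up to a constant factor, so the length of a
face is a free parameter. If all cores have length $\ell$, the count in the
introduction loses one parameter per face. We therefore expect the critical
number of relators in that model to be $q^{\ell/2}\ell^{-3+o(1)}$. A proof along
the lines above would need a sharper form of Lemma \ref{lem:euler} for bipartite
tiles.

It would also be interesting to remove the factor $\ell^{o(1)}$. For random
triangular groups, collapse is known to have a sharp threshold \cite{AFL}. We
expect that in our model it occurs at $N\sim c\,q^{\ell/2}\ell^{-4}$, for a
constant $c$ that may depend on $m$ and on the parity of $\ell$.

\end{document}
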